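\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,latexsym}

\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\eps}{\epsilon}
\newcommand{\real}{\mathbf{R}}
\newcommand{\comp}{\mathbf{C}}
\newcommand{\z}{\mathbf{Z}}
\newcommand{\T}{\mathbf{T}}
\renewcommand{\Re}{\mathrm{Re}\,}
\renewcommand{\Im}{\mathrm{Im}\,}
\newcommand{\Remark}{\vskip 2mm \noindent {\em Remark}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newenvironment{proof}{\vspace{.3cm}\noindent{\em Proof:}}{\hfill$\Box$\vspace{.3cm}}
\numberwithin{equation}{section}

\begin{document}

\begin{center}
\Large {\bf Strongly elliptic operators with incomplete systems of root vectors}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip
\noindent {\bf AMS Subject Classification:} 35P10, 35J47, 47A10, 58J50

\vspace*{1cm}
\noindent {\bf Abstract}: We construct strongly elliptic second order
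differential operators on closed manifolds whose root vectors span a subspace
of infinite codimension. Systems of this kind exist precisely in dimensions
$n\geq 3$, and there are scalar examples for $n\geq 5$. In dimension two, we
show that the angle in Agmon's completeness theorem is optimal for systems.

\section{Introduction and main results}

In~\cite{Agmon}, S. Agmon proved that the root vectors of an elliptic operator,
that is, its eigenfunctions and generalized eigenfunctions, are complete when
the values of the principal symbol leave sufficiently many directions free. Let
us recall the result for a second order differential operator $P$ with smooth
coefficients, acting on the sections of a Hermitian vector bundle over a closed
manifold $M$ of dimension $n$. Let $p$ be the principal symbol of $P$, and
assume that for some $0<\theta\leq \pi$,
\begin{equation}
\label{1.1}
\mathrm{Spec}\,p(x,\xi)\subset \{\lambda\neq 0;\ \abs{\arg \lambda}<\theta\},
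\quad (x,\xi)\in T^*M\setminus 0.
\end{equation}
Then $P$, with the domain $H^2$, has a compact resolvent, which is
${\cal O}(\abs{z}^{-1})$ far out on every ray outside of this sector. The
theorem, which has its roots in the work of Keldysh~\cite{Ke}, says that the
root vectors of $P$ span a dense subspace of $L^2$ if (\ref{1.1}) holds with
\begin{equation}
\label{1.2}
\theta=\pi/n.
\end{equation}
See~\cite{Agr} for the version on closed manifolds. Indeed, if $f$ is
orthogonal to the root vectors, then $(P^*-z)^{-1}f$ is entire of order at most
$n/2$, and (\ref{1.2}) allows one to apply the Phragm\'en--Lindel\"of theorem.

It is natural to ask whether (\ref{1.2}) is only a limitation of this proof. The
question is most pressing for strongly elliptic operators, $\Re p>0$, which
generate holomorphic semigroups and satisfy (\ref{1.1}) with $\theta=\pi/2$. For
them, Agmon's theorem gives completeness in general only when $n\leq 2$.
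Incomplete abstract operators go back to Hamburger~\cite{Ha}, see
also~\cite{DFP}. Elliptic differential operators without a complete system of
root vectors were found by Seeley~\cite{Se} and by Agranovich and
Markus~\cite{AM}. The simplest one is $e^{ix}(D_x+\frac12)$ on the circle, whose
spectrum is empty. In those examples, however, the principal symbol admits no
spectral cut. The issue also arises in the theory of sectorial
projections~\cite{Po},~\cite{BLZ}. As far as we know, it has remained open
whether completeness can fail for an elliptic differential operator with a
spectral cut, and in particular for a strongly elliptic one.

The purpose of this paper is to show that it can. Our main result is as follows.

\begin{theo}
For every $n\geq 3$, there is a strongly elliptic second order differential
operator $P$ with smooth coefficients, acting on a vector bundle of rank two
over $\T^n$ and having a scalar principal symbol, such that the closed span of
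the root vectors of $P$ has infinite codimension in $L^2$. For every $n\geq 5$,
there is a scalar operator with these properties, acting on functions on a
closed manifold of dimension $n$. In both cases, the equation
$\partial_su+P^*u=0$ has a smooth solution $u\not\equiv 0$ such that
\begin{equation}
\label{1.3}
\norm{u(s)}_{L^2}\leq Ce^{-s^3/C},\quad s\geq 0.
\end{equation}
\end{theo}

In dimension two we find the exact threshold.

\begin{theo}
For every $\theta\in(\pi/2,\pi]$, there is a second order differential operator
$P$ with real analytic coefficients, acting on a vector bundle of rank three
over $\T^2$, which satisfies {\rm (\ref{1.1})} and for which the closed span of
the root vectors has infinite codimension in $L^2$.
\end{theo}

Thus all strongly elliptic second order systems on closed $n$-dimensional
manifolds have complete root vectors if and only if $n\leq 2$, and
(\ref{1.1}) alone implies completeness only when $n=1$. Remarks below give
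examples for the Dirichlet problem in a Euclidean domain and for first order
systems. We do not determine the optimal angle for $n\geq 3$, nor do we decide
the scalar case for $n=2,3,4$.

The idea behind Theorem 1.1 comes from Hitrik's work~\cite{Hi}, which extends
the complex rotation used by Davies~\cite{Da} for the non-selfadjoint harmonic
oscillator. There, the real phase space is replaced by $T^*(e^{i\vartheta}\real)$
in one region and is left unchanged elsewhere, and this turns a strongly
non-normal operator into a function of the harmonic oscillator. We use such a
localized rotation in the opposite direction. We start with
$D_t^2+e^{2i\vartheta}N$, where $N$ is a harmonic oscillator, realized as the
Landau Hamiltonian on $\T^2$, and rotate the $t$-axis by the angle $\vartheta$
over an interval. The equation on each Landau level remains explicitly solvable,
but a wave with spectral parameter $\zeta$ that crosses the interval and returns
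is amplified by a factor $\exp(c\abs{\zeta}^{1/2})$. Two lower order terms,
supported where the axis is not rotated, pass the wave on from each level to the
next one. About $\abs{\zeta}$ levels take part, and so we reach the order of
growth $3/2$, which is what the Phragm\'en--Lindel\"of theorem cannot handle in
a half-plane.

The resulting operator behaves like a weighted shift, as do the abstract
examples in~\cite{Ha},~\cite{DFP}. Passing a solution through a sequence of
modes is also the mechanism in Meshkov's example~\cite{Me} of superexponential
decay for a heat equation. There the potential depends on time, whereas the
equation in Theorem 1.1 is autonomous.

\section{Proof of Theorem 1.1}

We shall construct the adjoint $T=P^*$. We begin with a criterion that will be
used for both theorems. Let $0<\theta_1\leq\theta_2<\pi$, and put
$$
S=\{\zeta\neq 0;\ \abs{\arg\zeta}\leq\theta_2\},\quad
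S'=\{\zeta\in S;\ \abs{\arg\zeta}\geq\theta_1\}.
$$
Let $\Gamma\subset S$ be a simple curve which crosses the positive axis once. We
assume that it consists of a compact smooth arc and of two half-lines, going to
infinity in the two components of $S'$.

\begin{prop}
Let $T$ be a closed densely defined operator in a Hilbert space ${\cal H}$, with
non-empty resolvent set, and let ${\cal H}_k$, $k\geq 0$, be mutually orthogonal
closed subspaces. Let $U_k$, $E_k$ be ${\cal H}$-valued functions, holomorphic
near $S$, with $U_k(\zeta)\in{\cal D}(T)\cap{\cal H}_k$, $E_0=0$, and
\begin{equation}
\label{2.1}
(T-\zeta)U_k=E_k-E_{k+1},\quad \norm{E_k}\leq C(k+1)\norm{U_k}.
\end{equation}
Assume that each $U_k$ decays exponentially at infinity in $S'$, that
$U_0(\zeta)$ is unbounded as $\zeta\to+\infty$, and that
\begin{equation}
\label{2.2}
\norm{U_k(\zeta)}\leq Ce^{-\abs{\zeta}/C},\quad \zeta\in k\Gamma,\ k\geq 1.
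\end{equation}
Then $f=\sum_k\int_\Gamma U_k(\zeta)\,d\zeta$ is in the domain of every power of
$T$. The vectors $T^jf$, $j\geq 0$, are linearly independent and orthogonal to
all root vectors of $T^*$.
\end{prop}

\begin{proof}
Let $q\neq 0$ be a polynomial, and put
$$
f_{q,k}=\int_{\rho\Gamma}q(\zeta)U_k(\zeta)\,d\zeta,\qquad
v_k(z)=\int_{\rho\Gamma}\frac{q(\zeta)U_k(\zeta)}{\zeta-z}\,d\zeta,
$$
where $\rho$ is so large that $\abs{\zeta}>\abs{z}+1$ on $\rho\Gamma$. By
Cauchy's theorem the integrals do not depend on $\rho$, and $v_k$ is entire.
Taking $\rho=k$ and using (\ref{2.2}), we see that they are
${\cal O}(e^{-k/C})$, locally uniformly in $z$. The same is true with $E_k$ in
place of $U_k$. Hence $f_q=\sum f_{q,k}$ converges, and $v=\sum v_k$ is entire.
The right hand sides in (\ref{2.1}) telescope, and since $T$ is closed, we get
$$
Tf_q=f_{\zeta q},\qquad (T-z)v(z)=f_q,\quad z\in\comp.
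$$
In particular $f_q=q(T)f$. Differentiation of the second identity gives
$f_q=(T-z)^{m+1}v^{(m)}(z)/m!$ for all $m$ and $z$, so that $f_q$ is orthogonal
to the root vectors of $T^*$.

Suppose that $f_q=0$. Then $v$ vanishes on the resolvent set of $T$, hence
everywhere, and by orthogonality $v_0\equiv 0$. For large positive $z$, the
residue theorem gives
$$
0=v_0(z)=\int_\Gamma\frac{q(\zeta)U_0(\zeta)}{\zeta-z}\,d\zeta\pm 2\pi i\,q(z)U_0(z).
$$
The integral is bounded as $z\to+\infty$. Then so is $U_0$, which is a
contradiction.
\end{proof}

We next recall how the harmonic oscillator is realized on a compact manifold,
see~\cite{Fo}. Let ${\cal N}$ be the quotient of $\real^3$ by the group
generated by the maps sending $(x,y,z)$ to $(x+1,y,z+y)$, $(x,y+1,z)$, and
$(x,y,z+1)$. The vector fields $X=\partial_x$, $Y=\partial_y+x\partial_z$,
$Z=\partial_z$ form a frame on ${\cal N}$. The functions with $Zu=2\pi iu$ are
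the sections of a Hermitian line bundle $L$ over $\T^2$. The map
$$
\psi\mapsto e^{2\pi iz}\sum_{j\in\z}\psi(x+j)e^{2\pi ijy}
$$
is unitary from $L^2(\real)$ onto $L^2(\T^2;L)$, and under it the operators
$$
a=\frac{X-iY}{\sqrt{4\pi}},\qquad a^*=-\frac{X+iY}{\sqrt{4\pi}}
$$
correspond to $(\pm\partial_x+2\pi x)/\sqrt{4\pi}$. The Hermite functions
therefore give smooth orthonormal sections $e_k$, $k\geq 0$, with
$$
ae_k=\sqrt{k}\,e_{k-1},\qquad a^*a\,e_k=ke_k.
$$
We write $\sigma$ for the principal symbol of $a$. It does not vanish on
$T^*\T^2\setminus 0$.

\bigskip
\noindent We shall now introduce the deformation. Let $\pi/8\leq\vartheta<\pi/4$
and $0<\delta<1/4$. Eventually $\pi/4-\vartheta$ and $\delta$ will be small but
fixed. Until they have been chosen, $C$ and $C_0$ denote absolute constants,
while the constants in ${\cal O}(\cdot)$ may depend on $\vartheta$ and $\delta$,
but not on $k$, $j$, $\zeta$.

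Functions of $t\in\real/4\z$ will be even, and we describe them on $[0,2]$. Let
$\alpha\in C^\infty(\real/4\z)$ be even, with $0\leq\alpha\leq\vartheta$,
$\alpha=0$ on $[0,\delta]\cup[1,2]$, and $\alpha=\vartheta$ on
$[2\delta,1-\delta]$. Put
$$
\gamma(t)=\int_0^te^{i\alpha(s)}ds,\quad
\partial_\gamma=e^{-i\alpha(t)}\partial_t,\quad
\omega=\gamma(2),\quad d=\gamma(1)-\delta.
$$
Then $\gamma(t)=t$ on $[0,\delta]$ and $\omega-\gamma(t)=2-t$ on $[1,2]$.
Moreover,
\begin{equation}
\label{2.3}
\omega=d+1+\delta,\quad 0\leq\arg\omega\leq\pi/8,\quad 1\leq\abs{\omega}\leq 2,
\quad |d-e^{i\vartheta}|\leq C\delta.
\end{equation}
Let $w(s)=s^{-1/2}e^{-1/s}$ for $s>0$. We have $0<w<1$ and
\begin{equation}
\label{2.4}
\int_0^\infty w(s)e^{-\lambda s}ds=\sqrt{\pi/\lambda}\;e^{-2\sqrt{\lambda}},
\quad\Re\lambda>0.
\end{equation}
Choose even functions $W_0,W_1\in C^\infty(\real/4\z;[0,1])$ such that
\begin{align*}
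&W_0=0\ \hbox{on}\ [\delta,2], && W_0(t)=w(\delta-t)\ \hbox{for}\ \delta/2\leq t<\delta,\\
&W_1=0\ \hbox{on}\ [0,1], && W_1(t)=w(t-1)\ \hbox{for}\ 1<t\leq 3/2.
\end{align*}
On the sections of $L\oplus L$ over $(\real/4\z)\times\T^2$, we consider
\begin{equation}
\label{2.5}
T=\begin{pmatrix}T_0&W_0(t)a\\ W_1(t)&T_0\end{pmatrix},\qquad
T_0=-\partial_\gamma^2+e^{2i\vartheta}a^*a.
\end{equation}
The principal symbol is the scalar
$e^{-2i\alpha(t)}\xi_t^2+e^{2i\vartheta}\abs{\sigma}^2$. Since
$2\vartheta<\pi/2$, both $T$ and $T^*$ are strongly elliptic.

Let ${\cal H}_k$ be the space of sections $(A(t)e_k,B(t)e_k)$, and put
$\kappa_k^2=e^{2i\vartheta}k-\zeta$. The sections $u_k=(A_ke_k,B_ke_k)$ satisfy
(\ref{2.1}), with $E_k=(\sqrt{k}\,W_0B_ke_{k-1},0)$, provided that
\begin{equation}
\label{2.6}
(\kappa_k^2-\partial_\gamma^2)A_k=-\sqrt{k+1}\,W_0B_{k+1},\qquad
(\kappa_k^2-\partial_\gamma^2)B_k=-W_1A_k.
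\end{equation}
To solve these equations, we introduce, for $0\leq t\leq 2$,
$$
c_k=\cosh(\kappa_k\gamma(t)),\quad
\widetilde{c}_k=\cosh(\kappa_k(\omega-\gamma(t))),\quad
\chi_k=\kappa_k\sinh(\kappa_k\omega),
$$
$$
K_kg(t)=\widetilde{c}_k(t)\int_0^tc_kg\,d\gamma+c_k(t)\int_t^2\widetilde{c}_kg\,d\gamma.
$$
All of these are even in $\kappa_k$, and so they are entire in $\zeta$. We have
$(\kappa_k^2-\partial_\gamma^2)K_kg=\chi_kg$, and the derivative of $K_kg$
vanishes at $0$ and at $2$. Hence $K_k$ acts on the smooth even functions on
$\real/4\z$. The supports of $W_0$ and $W_1$ are disjoint, and therefore
\begin{equation}
\label{2.7}
K_k(W_0c_{k+1})=m_k\widetilde{c}_k\ \hbox{on}\ [\delta,2],\qquad
K_kW_1K_k(W_0c_{k+1})=F_kc_k\ \hbox{on}\ [0,1],
\end{equation}
where $F_k=m_k\widetilde{m}_k$ and
$$
m_k=\int_0^\delta W_0\cosh(\kappa_kt)\cosh(\kappa_{k+1}t)\,dt,\qquad
\widetilde{m}_k=\int_1^2W_1\cosh^2(\kappa_k(2-t))\,dt.
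$$
No $F_k$ vanishes identically, since the products of hyperbolic cosines have
positive real parts when $\zeta$ is large and negative. With norms taken in
$L^\infty$, we also have
\begin{equation}
\label{2.8}
\abs{\chi_k}+\abs{F_k}+\norm{c_{k+1}}+\norm{K_k}\leq
\exp\big(C(1+k+\abs{\zeta})^{1/2}\big),\quad\zeta\in\comp.
\end{equation}

\begin{prop}
There exists $j_0=j_0(\delta,\vartheta)\geq 1$ such that for $j\geq j_0$, the
functions $F_j$ and $\chi_j^2$ have holomorphic logarithms in the disc
$\abs{\zeta}\leq j/2$, with
$$
\log F_j=2(1+\delta)\kappa_j+{\cal O}(j^{1/4}),\qquad
\log\chi_j^2=2\omega\kappa_j+{\cal O}(j^{1/4}).
$$
Here $\kappa_j=e^{i\vartheta}(j-e^{-2i\vartheta}\zeta)^{1/2}$, with the principal
branch of the square root.
\end{prop}

\begin{proof}
In the disc, $\kappa_j$ and $\kappa_{j+1}$ have moduli comparable to $j^{1/2}$
and arguments in $(0,\pi/3)$. By (\ref{2.3}),
$\Re(\kappa_j\omega)\geq j^{1/2}/C$, which gives the second formula. Let
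$\lambda=\kappa_j+\kappa_{j+1}$. Then $\Re\lambda\geq j^{1/2}/C$ and
$\kappa_{j+1}-\kappa_j={\cal O}(j^{-1/2})$, so that
$$
m_j=\frac14\int_0^\delta W_0e^{\lambda t}dt+{\cal O}(1)
=\frac{e^{\lambda\delta}}{4}\left(\int_0^\infty w(s)e^{-\lambda s}ds
+{\cal O}(e^{-\delta\Re\lambda/2})\right).
$$
By (\ref{2.4}), the last integral is $\exp{\cal O}(j^{1/4})$, and it dominates
the remainder when $j$ is large. Thus
$\log m_j=2\delta\kappa_j+{\cal O}(j^{1/4})$. In the same way,
$$
\widetilde{m}_j=\frac{e^{2\kappa_j}}{4}\left(\int_0^\infty w(s)e^{-2\kappa_js}ds
+{\cal O}(e^{-\Re\kappa_j})\right),
$$
and $\log\widetilde{m}_j=2\kappa_j+{\cal O}(j^{1/4})$.
\end{proof}

We increase $j_0$ so that the remainders in Proposition 2.2 are at most
$j^{1/2}$ in modulus. Both logarithms are then bounded by $Cj^{1/2}$, with an
absolute constant. For $j\geq j_0$, let $\ell_j$ and $\widetilde{\ell}_j$ be the
Taylor polynomials of degree one at $\zeta=0$ of $\log F_j$ and $\log\chi_j^2$.
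For $j<j_0$, put $\ell_j=\widetilde{\ell}_j=0$. The Cauchy inequalities give, for
$j\geq j_0$,
\begin{equation}
\label{2.9}
\begin{split}
&\abs{\ell_j(\zeta)}\leq C(j^{1/2}+j^{-1/2}\abs{\zeta}),\quad\zeta\in\comp,\\
&\abs{\log F_j-\ell_j}\leq Cj^{-3/2}\abs{\zeta}^2,\quad\abs{\zeta}\leq j/4,
\end{split}
\end{equation}
and likewise for $\chi_j^2$ and $\widetilde{\ell}_j$. It follows that
\begin{equation}
\label{2.10}
\sum_{j\geq 0}\left(\log^+|F_je^{-\ell_j}|+\log^+|\chi_j^2e^{-\widetilde{\ell}_j}|\right)
\leq C\abs{\zeta}^{3/2}+{\cal O}(1),\quad\zeta\in\comp.
\end{equation}
Indeed, the terms with $j\geq\max(j_0,4\abs{\zeta})$ are handled by the second
line of (\ref{2.9}), and those with $j<4\abs{\zeta}$ by (\ref{2.8}) and the first
line. The remaining terms, with $4\abs{\zeta}\leq j<j_0$, contribute
${\cal O}(1)$.

We may now define the entire functions
$$
\Lambda_k=e^{-\ell_k}\prod_{j<k}\frac{\chi_j^2e^{-\ell_j}}{\sqrt{j+1}}\;
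\prod_{j>k}F_je^{-\ell_j}.
$$
The infinite product converges locally uniformly by (\ref{2.9}), it does not
vanish identically, and
\begin{equation}
\label{2.11}
\sqrt{k+1}\,F_{k+1}\Lambda_{k+1}=\chi_k^2\Lambda_k.
\end{equation}
Put
$$
A_k=-\chi_k\Lambda_kK_k(W_0c_{k+1}),\qquad B_k=\Lambda_kK_kW_1K_k(W_0c_{k+1}).
$$
The second equation in (\ref{2.6}) is then clear. By (\ref{2.7}) we have
$B_{k+1}=\Lambda_{k+1}F_{k+1}c_{k+1}$ on the support of $W_0$, and the first
equation follows from (\ref{2.11}). Also, $B_0\not\equiv 0$.

It remains to estimate $\Lambda_k$. By Proposition 2.2, (\ref{2.3}), and the
Cauchy inequalities,
$$
\widetilde{\ell}_j-\ell_j=2de^{i\vartheta}j^{1/2}-de^{-i\vartheta}j^{-1/2}\zeta
+{\cal O}(j^{1/4}+j^{-3/4}\abs{\zeta}),\quad j\geq j_0.
$$
Summing over $j<k$ and using (\ref{2.8}), (\ref{2.9}), (\ref{2.10}), we get
\begin{align*}
\log\norm{u_k(\zeta)}\leq{}&\frac43\Re(de^{i\vartheta})k^{3/2}
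-2k^{1/2}\Re(de^{-i\vartheta}\zeta)+C\abs{\zeta}^{3/2}\\
&+{\cal O}\left((k+1)^{5/4}+(k+1)^{1/4}\abs{\zeta}\right).
\end{align*}
Here $\Re(de^{i\vartheta})\leq\cos 2\vartheta+C\delta$ and
$|de^{-i\vartheta}-1|\leq C\delta$. Young's inequality gives
$k^{1/2}\abs{\zeta}\leq k^{3/2}+\abs{\zeta}^{3/2}$ and
${\cal O}((k+1)^{1/4}\abs{\zeta})\leq\abs{\zeta}^{3/2}+{\cal O}((k+1)^{3/4})$.
The following result has therefore been established.

\begin{prop}
There is an absolute constant $C_0>0$ with the following property. For every
$\eps>0$, we can choose $\vartheta$ and $\delta$ so that there are entire
functions $u_k$, with values in the smooth elements of ${\cal H}_k$, which satisfy
{\rm (\ref{2.1})} for the operator {\rm (\ref{2.5})}, and for which
$u_0\not\equiv 0$ and
\begin{equation}
\label{2.12}
\log\norm{u_k(\zeta)}\leq\eps k^{3/2}-2k^{1/2}\Re\zeta+C_0\abs{\zeta}^{3/2}+{\cal O}(1),
\quad\zeta\in\comp,\ k\geq 0.
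\end{equation}
\end{prop}

We shall apply Proposition 2.1 with $\theta_1=\theta_2=5\pi/12$ to
$$
U_k(\zeta)=e^{\tau\zeta^{3/2}}u_k(\zeta),\qquad\tau=3(C_0+1).
$$
Define $r>0$ by $2(C_0+\tau+1)r^{1/2}=1$, and let $\Gamma$ be the boundary of
$\{\abs{\xi}\geq r,\ \abs{\arg\xi}\leq 5\pi/12\}$. We take $\eps=r^{3/2}/2$ and
fix $\vartheta$ and $\delta$ accordingly. By (\ref{2.12}),
$$
\norm{U_k(k\xi)}\leq{\cal O}(1)e^{k^{3/2}\Phi(\xi)},\qquad
\Phi(\xi)=\eps-2\Re\xi+C_0\abs{\xi}^{3/2}+\tau\Re\xi^{3/2}.
$$
On the half-lines of $\Gamma$ we have $\Re\xi>0$ and
$\Re\xi^{3/2}\leq-\abs{\xi}^{3/2}/3$, so that $\Phi\leq\eps-\abs{\xi}^{3/2}$. On
the arc we have $\Re\xi\geq r/4$, so that
$\Phi\leq\eps-r/2+(C_0+\tau)r^{3/2}=\eps-r^{3/2}$. Thus
\begin{equation}
\label{2.13}
\norm{U_k(\zeta)}\leq{\cal O}(1)e^{-\abs{\zeta}^{3/2}/2},\quad\zeta\in k\Gamma,\ k\geq 1.
\end{equation}
This gives (\ref{2.2}) and the decay of $U_k$ in $S'$ for $k\geq 1$. The decay of
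$U_0$ in $S'$ follows directly from (\ref{2.12}).

Suppose that $U_0$ is bounded on the positive axis. Choose $\psi$ so that the
entire function $g=(u_0|\psi)$ does not vanish identically, and let
$h(\phi)=\limsup_{\rho\to\infty}\rho^{-3/2}\log|g(\rho e^{i\phi})|$ be its
indicator. Then $h\leq C_0$ and $h(0)\leq-\tau<-C_0$. But the indicator of a
non-zero entire function of finite type with respect to the order $3/2$ satisfies
$h(0)+h(2\pi/3)\geq 0$, see~\cite{Le}. This is a contradiction.

All the assumptions of Proposition 2.1 hold, and so the closed span of the root
vectors of $P=T^*$ has infinite codimension.

To obtain (\ref{1.3}), we put
$$
u(s)=\sum_k\int_\Gamma e^{-s\zeta}U_k(\zeta)\,d\zeta,\quad s\geq 0.
$$
As in the proof of Proposition 2.1, we have $(\partial_s+T)u=0$ and
$u(0)=f\neq 0$, and all $T^j\partial_s^lu$ are continuous with values in $L^2$.
Hence $u$ is smooth. Given $\rho\geq 1$, we move the $k$-th contour to
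$\max(k,\rho)\Gamma$, where $\Re\zeta\geq\rho r/4$. We use (\ref{2.13}) on the
half-lines and on the arcs with $k\geq\rho$, and (\ref{2.12}) on the other arcs.
This gives
$$
\norm{u(s)}\leq{\cal O}(1)\exp\left({\cal O}(\rho^{3/2})-\rho rs/4\right).
$$
For large $s$ we take $\rho$ to be a small multiple of $s^2$, and (\ref{1.3})
follows.

\bigskip
\noindent We finally turn to the scalar example. On the five-dimensional
manifold $M=(\real/4\z)_t\times{\cal N}\times(\real/2\pi\z)_\varphi$, let
$$
\widetilde{T}=T_0-Z^2-4\pi^2+C_1D_\varphi(D_\varphi-1)
+W_0(t)\,a\,e^{-i\varphi}D_\varphi+W_1(t)\,e^{i\varphi}(1-D_\varphi).
$$
The real part of the principal symbol is at least
$$
\cos(2\vartheta)\left(\xi_t^2+\abs{\sigma}^2\right)+\xi_z^2+C_1\xi_\varphi^2
-\abs{\sigma}\abs{\xi_\varphi},
$$
so that $\widetilde{T}$ is strongly elliptic if $4C_1\cos 2\vartheta>1$. The
functions $A+Be^{i\varphi}$, where $A$ and $B$ are independent of $\varphi$ and
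satisfy $ZA=2\pi iA$, $ZB=2\pi iB$, form an invariant subspace. On it,
$\widetilde{T}$ acts on $(A,B)$ exactly as the matrix (\ref{2.5}). The same
functions $U_k$ can therefore be used for $\widetilde{T}$.

To increase the dimension, in either example, we take the product with a torus,
add $-\Delta$ in the new variables, and let $U_k$ be independent of them. The
proof of Theorem 1.1 is complete.

\Remark. The manifold $M$ is parallelizable, so it embeds into some $\real^N$
with a trivial normal bundle. A tubular neighborhood $\Omega$ is then
diffeomorphic to the product of $M$ and a ball. Let $\lambda_1$ and $\psi_1$ be
the first Dirichlet eigenvalue and eigenfunction of the ball. Proposition 2.1
applies to the Dirichlet realization of $\widetilde{T}-\Delta-\lambda_1$ and to
$U_k\otimes\psi_1$. Hence completeness can also fail for the Dirichlet problem
for a scalar strongly elliptic operator with smooth coefficients, in a smooth
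bounded domain $\Omega\subset\real^N$.

\section{Proof of Theorem 1.2}

We again use the Landau levels, but now the amplification from one level to the
next is given by a rational function. For small $\eta,\mu>0$, let
$$
R(\xi)=(1+\mu)(1-\mu\xi)R_\eta(\xi),\qquad
R_\eta(\xi)=\frac{(1-\xi)^2}{(1+\xi)^2+\eta\xi}.
$$
The zeros of $R$ are positive and its poles are negative. Write $R=q_3/q_2$,
where $\deg q_j=j$ and $q_3$ is monic. Let $J$ be the companion matrix of $q_3$,
and choose $b,c\in\comp^3$ so that $c^t(\xi-J)^{-1}b=1/R(\xi)$. On the sections
of $L\otimes\comp^3$ over $\T^2$, we consider
\begin{equation}
\label{3.1}
T=\frac12\,a\left(Ja^*+bc^ta\right)=\frac12\left(J(a^*a+1)+bc^ta^2\right).
\end{equation}
The principal symbol is $\frac12\abs{\sigma}^2(J+\nu bc^t)$, where
$\nu=\sigma^2/\abs{\sigma}^2$. Since $\det(\xi-J-\nu bc^t)=q_3-\nu q_2$, the
eigenvalues $\xi$ of $J+\nu bc^t$ satisfy $\abs{R(\xi)}=1$.

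If such an eigenvalue has $\Re\xi\leq 0$, then $\abs{R_\eta(\xi)}<1$. This means
that $\xi\neq 0$ and $\abs{\xi+\xi^{-1}-2}<\abs{\xi+\xi^{-1}+2+\eta}$, that is,
$\Re(\xi+\xi^{-1})>-\eta/2$. Hence $\cos(\arg\xi)>-\eta/4$. For a given
$\theta>\pi/2$, we conclude that $T$ and $T^*$ satisfy (\ref{1.1}) when $\eta$ is
small enough.

Take $\theta_1=2\pi/3$ and $\theta_2=3\pi/4$. The vector
$h(\xi)=R(\xi)(\xi-J)^{-1}b$ is holomorphic and bounded on $S$, and we have
$c^th=1$ and $(J-\xi)h=-Rb$. With $\beta_k=(k(k+\frac12))^{1/2}$ and
$\tau=2\log 2$, we put
$$
\varphi_k(\zeta)=e^{\tau\zeta}\prod_{j=1}^k\frac{j}{\beta_j}R\left(\frac{\zeta}{j}\right),
\qquad
U_k=\varphi_k\,h\left(\frac{\zeta}{k+1}\right)e_{2k+1},\qquad
E_k=\beta_k\varphi_k\,b\,e_{2k-1}.
$$
Since $a^2e_{2k+1}=2\beta_ke_{2k-1}$, we get (\ref{2.1}). Each $U_k$ is
$e^{\tau\zeta}$ times a rational function, so it decays exponentially in $S'$,
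and $U_0$ is unbounded on the positive axis. Only (\ref{2.2}) remains to be
verified. We let $\Gamma$ consist of the right half of the unit circle and of the
half-lines $\{-s\pm i(1+s);\ s\geq 0\}$.

\begin{prop}
For every small $\eta>0$, there are $\mu>0$ and $c_0>0$ such that
$$
\Psi(\xi):=\int_0^1\log\abs{R(\xi/u)}\,du+\tau\Re\xi\leq-c_0\abs{\xi},\quad\xi\in\Gamma.
$$
\end{prop}

\begin{proof}
Let $\Psi_\eta$ be defined in the same way, with $R_\eta$ in place of $R$. For
$\xi=x+iy$, we have
$$
\Psi_0(\xi)=-2\int_0^1\mathrm{artanh}\left(\frac{2ux}{u^2+\abs{\xi}^2}\right)du+2x\log 2.
$$
When $\abs{\xi}=1$ and $x>0$, the inequality $\mathrm{artanh}\,v>v$ gives
$\Psi_0<0$. On the half-lines, $x=-s$ and $\abs{y}=1+s$. Here we use
$\mathrm{artanh}\,v\leq v/(1-v^2)$, with
$v=2us/(u^2+\abs{\xi}^2)\leq s/\abs{\xi}$, and obtain
$$
\Psi_0\leq 2s\left(y^{-2}\abs{\xi}^2\log(1+\abs{\xi}^{-2})-\log 2\right).
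$$
The function $v\log(1+1/v)$ is concave, with the derivative $\log 2-1/2$ at
$v=1$, and $\abs{\xi}^2-1\leq 2(y^2-1)$. Hence
$$
\abs{\xi}^2\log(1+\abs{\xi}^{-2})\leq\log 2+(2\log 2-1)(y^2-1),
$$
and $\Psi_0\leq-2(1-\log 2)s(1-y^{-2})$. Thus $\Psi_0(\pm i)=0$, while
$\Psi_0\leq-\abs{\xi}/{\cal O}(1)$ on $\Gamma$ outside of any neighborhood of
$\pm i$.

The quantity $\xi u/(u+\xi)^2$ is bounded for $\xi\in S$ and $u>0$, so that
$$
\Psi_\eta=\Psi_0-\eta\int_0^1\Re\frac{\xi u}{(u+\xi)^2}\,du+{\cal O}(\eta^2),
$$
uniformly on $\Gamma$. At $\xi=\pm i$, the integrand is $2u^2/(1+u^2)^2>0$. For
small $\eta>0$, there is therefore $c_0>0$ such that
$\Psi_\eta\leq-2c_0\abs{\xi}$ on all of $\Gamma$. Finally,
$\log(1+v)\leq\sqrt{v}$ gives $\Psi-\Psi_\eta\leq\mu+2\sqrt{\mu\abs{\xi}}$. This
is at most $c_0\abs{\xi}$ on $\Gamma$ when $\mu$ is small.
\end{proof}

For $\xi\in\Gamma$, let $G(u)=\log\abs{R(\xi/u)}$. Since $e^{2G}$ is a rational
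function of $u$ of degree at most six, the number of intervals of monotonicity of
$G$ is bounded. We also have $G\leq{\cal O}(\log(2k\abs{\xi}))$ on $[1/k,1]$, and
the mean value of $G$ over any subinterval of $[0,1]$ of length $1/k$ is at least
$-{\cal O}(\log(2k\abs{\xi}))$. Comparing the sum with the integral on each
interval of monotonicity, we get
$$
\sum_{j=1}^kG(j/k)\leq k\int_0^1G(u)\,du+{\cal O}(\log(2k\abs{\xi})).
$$
Since $j\leq\beta_j$, Proposition 3.1 now gives
$\norm{U_k(k\xi)}\leq(2k\abs{\xi})^{{\cal O}(1)}e^{-c_0k\abs{\xi}}$ for
$\xi\in\Gamma$, which implies (\ref{2.2}). By Proposition 2.1, the operator
$P=T^*$ has the properties stated in Theorem 1.2.

\Remark. Write (\ref{3.1}) as $T=aB$, and consider the first order system
$$
Q=\begin{pmatrix}0&a\\ B&0\end{pmatrix},\qquad Q^2=T\oplus Ba.
$$
The eigenvalues of the principal symbols of $Q$ and $Q^*$ lie in the double
sector $\abs{\arg(\pm\lambda)}<\theta/2$, so the imaginary axis is a spectral
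cut. Every root vector of $Q^*$ is a root vector of $T^*\oplus(Ba)^*$, and hence
the root vectors of $Q^*$ are not complete. Here $\theta/2$ can be arbitrarily
close to $\pi/4$, which is the angle in Agmon's theorem for first order systems
on a surface.

\end{document}
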